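\documentclass[twoside,12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\bO{{\mathbb O}}
\def\g{\mathfrak g}
\def\l{\mathfrak l}
\def\p{\mathfrak p}
\def\t{\mathfrak t}
\def\gl{\mathfrak{gl}}
\def\sl{\mathfrak{sl}}
\def\so{\mathfrak{so}}
\def\sp{\mathfrak{sp}}
\def\bc{{\mathbf c}}
\def\bd{{\mathbf d}}
\def\cA{\mathcal A}
\def\cH{\mathcal H}
\def\cJ{\mathcal J}
\def\ro{{\mathrm o}}
\def\rs{{\mathrm s}}
\def\sub{\subseteq}
\def\lan{\langle}
\def\ran{\rangle}
\def\Ann{\operatorname{Ann}}
\def\Frac{\operatorname{Frac}}
\def\Grk{\operatorname{Grk}}
\def\Hom{\operatorname{Hom}}
\def\Ind{\operatorname{Ind}}
\def\mult{\operatorname{mult}}
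\def\rk{\operatorname{rk}}
\def\Spr{\operatorname{Spr}}
\def\Stab{\operatorname{Stab}}
\def\SO{\operatorname{SO}}
\def\Sp{\operatorname{Sp}}
\def\Spin{\operatorname{Spin}}

\title{Completely prime primitive ideals in enveloping algebras of classical Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\em Mathematics Subject Classification}: 17B35, 17B10, 17B08.}

\begin{document}

\begin{abstract}
We classify the completely prime primitive ideals of $U(\g)$ for $\g$ a symplectic or orthogonal Lie algebra, with no restriction on the central character or the associated variety. They are the ideals obtained by parabolic induction from an explicit list of maximal ideals, labelled by partitions into distinct parts. This extends M\oe glin's theorem for $\gl_n$ to all classical types. We deduce the list of rigid completely prime primitive ideals.
\end{abstract}

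\maketitle

\section{Introduction}

Let $\g$ be a complex reductive Lie algebra. A primitive ideal $J$ of $U(\g)$ is {\em completely prime} if $U(\g)/J$ is a domain. The set of all primitive ideals has been understood since the early 1980s, see \cite{BV,Ja}. By contrast, the completely prime ones have been determined only in type A, by M\oe glin \cite{Mo}, and in small rank, see for example \cite{Bo}. M\oe glin's theorem says that for $\gl_n$ they are the ideals induced from one dimensional modules for parabolic subalgebras. For the other classical Lie algebras McGovern \cite{McG} classified the completely prime {\em maximal} ideals. The general problem has remained open; an account of it is given in the introduction to \cite{GTW}.

Most recent progress has come from the finite $W$-algebras $U(\g,e)$, where $e \in \g$ is nilpotent. By \cite{Lo2}, each finite dimensional irreducible $U(\g,e)$-module determines a primitive ideal of $U(\g)$, and all primitive ideals arise in this way. Brown and Goodwin \cite{BG} used this to parameterize the primitive ideals with integral central character attached to even multiplicity orbits. One dimensional $U(\g,e)$-modules give completely prime ideals, which are called {\em Losev--Premet ideals} in \cite{GTW}. For classical $\g$ these are known by the work of Premet--Topley \cite{PT}, Losev \cite{Lo4}, Topley \cite{To} and Goodwin--Topley--Westaway \cite{GTW}. Losev \cite{Lo3} showed that they include every completely prime primitive ideal with integral central character. For general central characters there are others, as was discovered by Premet \cite[Remark 4.3]{Pr}; see also \cite{LP}.

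In this paper we solve the classification problem in types B, C and D. To state the result, let $\g = \g_N$ be $\sp_N$ or $\so_N$, and let $n = \lfloor N/2 \rfloor$. We write weights as elements of $\C^n$ in the standard coordinates, and we label central characters so that the trivial module has central character $\rho$.

Let $\bc$ be a partition of $N$ into distinct parts. Let $\bc'$ consist of the parts congruent to $N$ modulo $2$, and let $\bc''$ consist of the others. In each of $\bc'$ and $\bc''$ we give the parts alternating signs, beginning at the largest part. The first sign is $+$, except for $\bc'$ when $\g = \so_N$, where it is $-$. The {\em string} of a part $c$ consists of
\begin{align*}
&\text{the positive terms of } \tfrac c2,\ \tfrac c2-1,\ \tfrac c2-2, \dots &&\text{if $c$ has sign $+$},\\
&\text{the nonnegative terms of } \tfrac c2-1,\ \tfrac c2-2, \dots &&\text{if $c$ has sign $-$}.
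\end{align*}
Concatenating the strings gives a weight $\lambda_\bc \in \C^n$. We let $I_\bc$ be the maximal ideal of $U(\g_N)$ with central character $\lambda_\bc$. For a partition $\bd = (d_1 \ge d_2 \ge \dots)$ put $r(\bd) = d_1-d_2+d_3-\dots$. We call $\bc$ {\em admissible} if
\[
\g = \sp_N, \qquad \text{or} \qquad \bc'' \text{ is empty}, \qquad \text{or} \qquad r(\bc'') < r(\bc').
\]
For example, for $\so_9$ and $\bc = (4,3,2)$ we have $\bc' = (3^-)$ and $\bc'' = (4^+,2^-)$. So $\lambda_\bc = (2,1,\frac12,0)$, and $\bc$ is admissible because $4-2<3$. For $\sp_{2n}$ with $n \ge 3$, the partition $(n,n-1,1)$ gives the central character $\rho/2$ of Premet's example.

Let $\p \sub \g_N$ be the stabilizer of a (possibly empty) flag of isotropic subspaces, with Levi factor $\l = \gl_{k_1} \oplus \dots \oplus \gl_{k_t} \oplus \g_{N_0}$. Let $I_0$ be the annihilator of an irreducible $\g_{N_0}$-module $L$. We say that an ideal is {\em induced from $I_0$} if it has the form
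\[
\Ann_{U(\g)}\big(U(\g) \otimes_{U(\p)} (\chi \boxtimes L)\big)
\]
for some such $\p$ and some one dimensional module $\chi$ for $\gl_{k_1} \oplus \dots \oplus \gl_{k_t}$.

\begin{Theorem} \label{T:intro}
Let $\g = \sp_N$ or $\so_N$. The completely prime primitive ideals of $U(\g)$ are precisely the ideals induced from the ideals $I_\bc$, where $\bc$ is an admissible partition of some $N_0 \le N$ with $N_0 \equiv N \bmod 2$.
\end{Theorem}

Central characters built from such strings, and the study of the corresponding maximal ideals, go back to \cite{McG}. The main content of the theorem is that the list is exhaustive. A parametrization without repetitions is given in Corollary~\ref{C:param}. We do not treat the exceptional Lie algebras.

We call a completely prime primitive ideal {\em rigid} if it is not parabolically induced from a completely prime primitive ideal for a proper Levi subalgebra. A part $c$ of $\bc$ is {\em removable} if it has sign $-$ and $c-2$ is either zero or a part of $\bc$.

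\begin{Corollary} \label{C:rigid}
Let $\g = \sp_N$ or $\so_N$ be semisimple. The rigid completely prime primitive ideals of $U(\g)$ are the ideals $I_\bc$, where $\bc$ is an admissible partition of $N$ such that either
\begin{enumerate}
\item[(i)] $\bc$ has no removable part; or
\item[(ii)] $\g = \so_N$, $\bc''$ is not empty and $r(\bc') - r(\bc'') \le 2$.
\end{enumerate}
These ideals are pairwise distinct.
\end{Corollary}

The idea of the proof is to split a highest weight according to the classes of its entries modulo $\Z$. This attaches to a primitive ideal $J$ certain {\em factors}, which are primitive ideals for smaller Lie algebras. One of these Lie algebras is symplectic even when $\g$ is orthogonal. Although a completely prime $J$ need not be a Losev--Premet ideal, we show that its factors always are.

The paper is arranged as follows. Section~\ref{S:prelim} collects the results that we quote. In Section~\ref{S:rank} we show that the ranks of Harish-Chandra bimodules over a primitive quotient have no common factor; this allows us to compare Lie algebras with the same integral Weyl group. Section~\ref{S:comb} contains two lemmas on symbols. Section~\ref{S:pure} deals with the ideals that occur as factors, and its key results are Theorems~\ref{T:pure} and \ref{T:kappa}. In Section~\ref{S:class} we express the Goldie rank of an ideal in terms of its factors, in Theorem~\ref{T:product}, and then prove the classification.

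\section{Preliminaries} \label{S:prelim}

\subsection{Primitive ideals and cells} \label{ss:cells}

Let $G$ be a connected reductive group with simply connected derived group. Let $\g$ be its Lie algebra and $U = U(\g)$. Fix a Borel subgroup $B$ and a maximal torus of $B$, with Lie algebra $\t$, character lattice $X$ and Weyl group $W$. We write $M(\nu)$ and $L(\nu)$ for the Verma module and the irreducible module of highest weight $\nu-\rho$, and $I(\nu) = \Ann L(\nu)$. For a primitive ideal $J$, we write $\Grk J$ for the Goldie rank of $U/J$. So $J$ is completely prime if and only if $\Grk J = 1$.

Fix a coset $\Lambda \in \t^*/X$, with integral Weyl group $W_\Lambda$. Dominance of weights in $\Lambda$ refers to the positive integral roots. We say that $w \in W_\Lambda$ is {\em compatible} with a dominant $\lambda \in \Lambda$ if it is the longest element of $w\Stab(\lambda)$. This depends only on the left cell of $w$. The following facts can be found in \cite{Ja,Jo1,Jo2,Lu1}, given the Kazhdan--Lusztig theorem.

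\begin{enumerate}
\item[(P1)] For $\lambda$ dominant and $w$ compatible with $\lambda$, the ideal $I(w\lambda)$ depends only on the left cell $\sigma$ of $w$; we denote it by $I_\sigma(\lambda)$. The map $\sigma \mapsto I_\sigma(\lambda)$ is an isomorphism from the poset of left cells compatible with $\lambda$ to the poset of primitive ideals with central character $\lambda$. The maximal ideal is $I(\lambda)$. If $\alpha$ is a simple root of $\g$ that is not integral for $\nu$, then $I(s_\alpha\nu) = I(\nu)$.

\item[(P2)] There are integers $a_{w,v}$, depending only on the Coxeter group $W_\Lambda$, with the following property. Put $\Theta_w(\mu) = \sum_v a_{w,v}[M(v\mu)]$ for $\mu \in \Lambda$. For dominant $\mu$, this equals $[L(w\mu)]$ if $w$ is compatible with $\mu$, and is zero otherwise. The group $W_\Lambda$ acts on $\bigoplus_w \Z\Theta_w$ through the variable $\mu$. The $\Theta_w$ with $w^{-1}$ in a left cell $\sigma_1 \ge \sigma$ span a submodule. Its quotient by those with $\sigma_1 > \sigma$ is the {\em cell module} $[\sigma]$. We have $|\sigma_1 \cap \sigma_2^{-1}| = \dim\Hom_{W_\Lambda}([\sigma_1],[\sigma_2])$, where scalars are extended to $\C$.

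\item[(P3)] There is a polynomial $p_\sigma \in S(\t)$ with $\Grk I_\sigma(\lambda) = p_\sigma(\lambda)$ for all dominant $\lambda \in \Lambda$ compatible with $\sigma$. For fixed $w \in \sigma$, the Bernstein multiplicity of $L(w\lambda)$ is proportional to $p_\sigma(\lambda)$. If $\sigma$ is not compatible with $\lambda$, then some reflection in $\Stab(\lambda)$ sends $p_\sigma$ to $-p_\sigma$.

\item[(P4)] As $\sigma$ runs over the left cells in a two-sided cell, the $p_\sigma$ form a basis of the special representation $\pi \sub S^m(\t)$ of that cell. Here $m$ is the least degree with $\Hom_{W_\Lambda}([\sigma],S^m(\t)) \ne 0$, and this space is one dimensional. The associated variety of $I_\sigma(\lambda)$ is the closure of a nilpotent orbit $\bO$. The $W$-module generated by $\pi$ corresponds to $\bO$ and the trivial local system under the Springer correspondence.
\end{enumerate}

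We write $\Spr(\bO)$ for the top cohomology of a Springer fibre over $\bO$, normalized so that the zero orbit gives the sign representation of $W$.

\subsection{Harish-Chandra bimodules and finite $W$-algebras} \label{ss:HC}

By a {\em bimodule} we mean a finitely generated $U$-bimodule whose adjoint action is integrated to an algebraic action of $G$. The Chevalley antiautomorphism fixes all primitive ideals, so left and right can be interchanged in statements about bimodules.

For dominant $\lambda \in \Lambda$, let $\cH_\lambda$ be the functor of $G$-finite linear maps from $M(\lambda)$. It is exact on category $\mathcal O$ and commutes with tensoring by finite dimensional modules. Let $\mu \in \Lambda$ be dominant and let $w$ be compatible with $\mu$. Then
\[
H(w,\mu,\lambda) = \cH_\lambda L(w\mu)
\]
is zero unless $w^{-1}$ is compatible with $\lambda$. In that case it is simple, with left annihilator $I(w\mu)$ and right annihilator $I(w^{-1}\lambda)$. Each simple bimodule with right central character $\lambda$ arises from exactly one pair $(w,\mu)$. If $\lambda$ is regular and $d$ is the distinguished involution in $\sigma$, then $H(d,\lambda,\lambda)$ is the smallest nonzero ideal of $U/I_\sigma(\lambda)$. For all of this see \cite{BeG}, \cite[Kapitel 6, 7]{Ja} and \cite[\S2]{BL}.

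Let $J$ be a primitive ideal with associated variety $\overline\bO$. The {\em rank} $\rk H$ of a finitely generated right $U/J$-module $H$ is the length of $H \otimes_{U/J} \Frac(U/J)$. The Bernstein multiplicity in dimension $\dim\bO$ is additive and vanishes on torsion modules, so it is proportional to the rank. For a bimodule $H$ with $HJ = 0$ this gives
\begin{equation} \label{e:rank}
\frac{\rk H}{\Grk J} = \frac{\mult H}{\mult (U/J)},
\end{equation}
where $\mult$ denotes the multiplicity of $\overline\bO$ in the associated cycle.

Let $e \in \bO$, and let $Q$ be the centralizer in $G$ of an $\sl_2$-triple containing $e$. Losev \cite[Theorems 1.2.2 and 1.3.1]{Lo2} constructed an exact tensor functor $H \mapsto H_\dagger$ to $Q$-equivariant $U(\g,e)$-bimodules. If $H$ is supported on $\overline\bO$, then $\dim H_\dagger = \mult H$. On such bimodules, modulo those supported on the boundary of $\bO$, the functor is fully faithful and its image is closed under subquotients.

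The algebra $(U/J)_\dagger$ is a semisimple quotient of $U(\g,e)$, and its irreducible modules form one $Q$-orbit. Let $V_J$ be one of them and let $y(J)$ be their number, so that
\[
\mult(U/J) = y(J)(\dim V_J)^2.
\]
We have $\Grk J \le \dim V_J$ by \cite[Proposition 3.4.6]{Lo1}. The ideal $J$ is a {\em Losev--Premet ideal} if $\dim V_J = 1$, and it is {\em multiplicity free} if also $y(J)=1$. Finally, by \cite[Theorem 1.1]{LO} and \cite[Theorem 5.2, Corollary 5.3]{BL},
\begin{equation} \label{e:BL}
y(I_\sigma(\lambda)) = \dim\Hom_{W_\Lambda}([\sigma],\Spr(\bO)).
\end{equation}

\subsection{Induction in classical Lie algebras} \label{ss:ind}

By Conze's theorem \cite[Theorem 3.1]{Co}, an ideal induced from a completely prime primitive ideal is completely prime and primitive. Its associated variety is the closure of the induced orbit, see \cite[\S2]{GTW}.

For an adjoint orbit $\bO \sub \g_N$, let $r(\bO)$ be the number of Jordan blocks of odd size with eigenvalue zero. Put
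\[
h(\bO) = \begin{cases} r(\bO)/2 & \text{if } \g_N = \sp_N, \\ \max\{0, \lfloor (r(\bO)-1)/2 \rfloor\} & \text{if } \g_N = \so_N. \end{cases}
\]
The {\em columns} of a nilpotent orbit are the parts of the transpose of its Jordan type. If they form the partition $\bd$, then $r(\bO) = r(\bd)$.

Suppose that $\bO$ is induced from $\gl_k \oplus \g_{N-2k}$ and an orbit $\bO_0 \sub \g_{N-2k}$ of Jordan type $(p_1 \ge p_2 \ge \dots)$. Add $2$ to $p_1,\dots,p_k$. If the result is a Jordan type for $\g_N$, then it is that of $\bO$, and we call this a step of {\em type I}. Otherwise $p_k = p_{k+1}$, and one also replaces $(p_k+2,p_k)$ by $(p_k+1,p_k+1)$; this is a step of {\em type II}. See \cite[\S7.3]{CM}. A step of type I adds two equal columns and preserves $r$. A step of type II increases $r$ by $2$ for $\so_N$, and decreases it by $2$ for $\sp_N$. The next lemma is well known, compare \cite{He}.

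\begin{Lemma} \label{L:degree}
Let $\bO \sub \g_N$ be induced from $\gl_{k_1} \oplus \dots \oplus \gl_{k_t} \oplus \g_{N_0}$ and $\bO_0 \sub \g_{N_0}$. Then the generalized Springer map has degree $2^{h(\bO)-h(\bO_0)}$ for $\so_N$, and $2^{h(\bO_0)-h(\bO)}$ for $\sp_N$.
\end{Lemma}

\begin{proof}
It suffices to treat one step. The fibre over $e \in \bO$ is a $G^e$-orbit of $k$-dimensional isotropic subspaces $Y \sub \ker e$ such that $e$ induces an element $e_0 \in \bO_0$ on $Y^\perp/Y$. Let $p = p_k$. The ranks of $e^p$ and $e_0^p$ differ by $2k$, which forces $Y \sub e^p(Y^\perp)$. So $Y$ lies in $\ker e \cap \operatorname{im} e^p$, and it is isotropic for the form $(e^pa,e^pb) \mapsto (a,e^pb)$ on this space.

In type I this space has dimension $k$, so $Y$ is unique. In type II it has dimension $k+1$ and the form is symmetric of rank $2$, so there are two isotropic hyperplanes. They are interchanged by $G^e$, except when $\g_N = \so_N$ and $r(\bO_0) = 0$.
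\end{proof}

We now recall the properties of Losev's orbit method map $\cJ$, from adjoint orbits to primitive ideals.

\begin{Theorem}[\cite{Lo4,LMM,To}] \label{T:orbit}
Let $\bO_0 \sub \g_{N_0}$ denote a nilpotent orbit with distinct columns.
\begin{enumerate}
\item[(i)] The map $\cJ$ is a bijection from the adjoint orbits in $\g_N$ to the Losev--Premet ideals.
\item[(ii)] The ideal $\cJ(\bO_0)$ is maximal and multiplicity free, with associated variety $\overline\bO_0$. Give the columns alternating signs, starting with $+$ for $\sp_{N_0}$ and with $-$ for $\so_{N_0}$. Then the central character of $\cJ(\bO_0)$ is the concatenation of their strings.
\item[(iii)] If $J$ is induced from $\cJ(\bO_0)$, then $\mult(U/J)$ is at most the degree of the generalized Springer map.
\item[(iv)] Each ideal $J = \cJ(\bO_1)$ is induced from some $\cJ(\bO_0)$ with $h(\bO_0) = h(\bO_1)$, in such a way that equality holds in (iii).
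\end{enumerate}
\end{Theorem}

Part (i) is \cite[Theorem 5.3]{Lo4} together with \cite[Theorem 1.2]{To}. The orbits $\bO_0$ are the birationally rigid ones, together with the orthogonal orbits $(2^{2j},1^2)$, which are birationally induced from $\gl_{2j+1}$. So (ii) is \cite[Proposition 8.2.3, Theorem 8.5.1]{LMM}. Let $G/Z \to G/G^e$ be the cover given by the generalized Springer map. An induced ideal is the kernel of a map $U \to \cA$, where $\cA$ is a filtered quantization of $\C[G/Z]$, and this gives (iii).

By the construction in \cite[\S\S4--5]{Lo4}, the ideal $\cJ(\bO_1)$ is such a kernel. Here $\bO_1$ is birationally induced from $\bO_0$, so $h(\bO_0) = h(\bO_1)$ by Lemma~\ref{L:degree}, and $\C[\bO_1]$ is the Poisson deformation of $\C[G/Z]$ with the same parameter as $\cA$. The equality in (iv) comes from Losev's proof of injectivity, and we recall the argument. We have $\cA_\dagger = \C[G^e/Z]$, and $\cA$ is recovered from $\cA_\dagger$ by the right adjoint of $\dagger$, see \cite[\S5]{Lo4}. The image of $U(\g,e)$ in $\cA_\dagger$ is $\C[G^e/Z_1]$ for some $Z_1 \supseteq Z$. Component groups of nilpotent centralizers in $\SO_N$ and $\Sp_N$ are abelian, so $Z_1/Z$ acts on $\cA_\dagger$ by $Q$-equivariant automorphisms fixing this image. Hence these deck transformations lift to $\cA$. They therefore fix its parameter, and lift to $G$-equivariant Poisson automorphisms of $\bO_1$, see \cite[\S3.7]{Lo4}. Such an automorphism preserves the moment map, so it is trivial. Thus $Z_1 = Z$.

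\section{Ranks of Harish-Chandra bimodules} \label{S:rank}

In this section $G$ is as in \S\ref{ss:cells}. The following lemma is a noncommutative analogue of a consequence of Merkurjev's theorem on equivariant $K$-theory \cite{Me}. That theorem was applied to Azumaya algebras on nilpotent orbits in \cite{LP}.

\begin{Lemma} \label{L:gcd}
Let $J$ be a primitive ideal. The ranks of the simple bimodules with right annihilator $J$ have greatest common divisor $1$.
\end{Lemma}

\begin{proof}
Let $R = \bigoplus_i R_i$ be the Rees algebra of $U/J$ for the standard filtration, with parameter $\hbar \in R_1$. It is Noetherian and generated by $R_1$. Let $D$ be the Gelfand--Kirillov dimension of $U/J$. By \S\ref{ss:HC} there is a constant $c>0$ such that
\begin{equation} \label{e:hilbert}
\rk\big(Y/(\hbar-1)Y\big) = c \lim_{i \to \infty} i^{-D}\dim Y_i
\end{equation}
for every finitely generated graded right $R$-module $Y$; the $\hbar$-torsion of $Y$ does not contribute to the limit.

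Take a right ideal of $U/J$ of rank $1$, and let $Y^0 \sub R$ be its Rees ideal. For each $j$, consider the tuples of subspaces $(Y_i \sub R_i)_{i \le j}$ with $\dim Y_i = \dim Y^0_i$ and $Y_{i-1}R_1 \sub Y_i$. They form a nonempty projective $B$-variety. By Borel's theorem its set of fixed points is nonempty, and this set is compact in the complex topology. So the inverse limit of these sets is nonempty. We obtain a $B$-stable graded right ideal $Y \sub R$ for which \eqref{e:hilbert} equals $1$.

The group $K_0(G/B)$ is spanned by the line bundles attached to weights $\nu \in X$, see \cite{St}. Expressing the class of a point in terms of them gives integers $n_\nu$, almost all zero, such that
\[
\dim E = \sum_{\nu,j} (-1)^j n_\nu \dim R^j\Ind_B^G(E \otimes \C_\nu)
\]
for all finite dimensional $B$-modules $E$.

Each $Y^{\nu,j} = R^j\Ind_B^G(Y \otimes \C_\nu)$ is a graded $G$-equivariant right $R$-module, and it is finitely generated. Indeed, every finitely generated graded $B$-equivariant module is a quotient of some $E \otimes R$, and $R^j\Ind_B^G(E \otimes R) = R^j\Ind_B^G(E) \otimes R$. So finite generation follows for all such modules by descending induction on $j$. Now take $E = Y_i$ above and use \eqref{e:hilbert}, to get
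\[
1 = \sum_{\nu,j} (-1)^j n_\nu \rk\big(Y^{\nu,j}/(\hbar-1)Y^{\nu,j}\big).
\]

A finitely generated $G$-equivariant right $U/J$-module is a bimodule of finite length: the left action of $\g$ is the sum of the right action and the differential of the $G$-action. Its composition factors with right annihilator larger than $J$ have rank zero. The lemma follows.
\end{proof}

Fix a left cell $\sigma \sub W_\Lambda$. By (P4) there is a nonzero $W_\Lambda$-map $[\sigma] \to S^m(\t)$, unique up to a scalar. Let $F_w$ be the image of $\Theta_w$, for $w \in \sigma^{-1}$. As $m$ is minimal, we can take the $F_w$ to be polynomials over $\Q$ in the integral coroots. Let $\Lambda_1 \sub \t^*$ be a Zariski dense set on which these coroots take integer values. We define the positive rational number $g_\sigma(\Lambda_1)$ by
\[
g_\sigma(\Lambda_1)\,\Z = \sum_{w \in \sigma^{-1}} \sum_{\mu \in \Lambda_1} F_w(\mu)\,\Z .
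\]
These definitions involve only the Coxeter group $W_\Lambda$ and its action on $\t^*$. The integers $z_w$ in the next statement are Joseph's scale factors \cite{Jo1}.

\begin{Proposition} \label{P:rank}
Put $q_w = F_w/g_\sigma(\Lambda)$ for $w \in \sigma^{-1}$. After possibly changing the sign of all the $F_w$, the following hold.
\begin{enumerate}
\item[(i)] Each simple bimodule $H(w,\mu,\lambda)$ has right rank $q_w(\mu)$.
\item[(ii)] If $w$ lies in the left cell $\sigma_1$, then $q_w = z_w p_{\sigma_1}$ for a positive integer $z_w$.
\item[(iii)] We have $p_\sigma = q_d$, where $d$ is the distinguished involution in $\sigma$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Fix a dominant $\lambda$ compatible with $\sigma$, and let $J = I_\sigma(\lambda)$. Let $\Theta$ lie in the submodule described in (P2). Then each $\cH_\lambda\Theta(\mu)$ is an integer combination of simple bimodules annihilated by $J$ on the right, so its rank is defined. This rank is zero for the families belonging to cells above $\sigma$. So $f_w(\mu) = \rk\cH_\lambda\Theta_w(\mu)$ defines a $W_\Lambda$-map $\Theta_w \mapsto f_w$ from $[\sigma]$ to the integer valued functions on $\Lambda$.

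For a finite dimensional $G$-module $E$ we have
\[
\sum_\nu (\dim E_\nu) f_w(\mu+\nu) = (\dim E) f_w(\mu).
\]
So $f_w$ is annihilated by the augmentation ideal of $\C[X]^W$, acting by translations. The ideal that this generates in $\C[X]$ contains a power of the augmentation ideal of $\C[X]$. Hence $f_w$ is a polynomial.

Let $\mu$ be regular and dominant. Then $H(w,\mu,\lambda) \otimes \Frac(U/J)$ is a left module for $\Frac(U/I(w\mu))$, which is a matrix ring of size $p_{\sigma_1}(\mu)$ over a division ring. So $f_w(\mu) = z\,p_{\sigma_1}(\mu)$, where $z$ is the length of its tensor product with the simple right $\Frac(U/I(w\mu))$-module. Translation functors give Morita equivalences between the algebras $U/I(w\mu)$ for the various regular dominant $\mu$, and these match the bimodules $H(w,\mu,\lambda)$. Thus $z$ is independent of $\mu$, and $f_w = z\,p_{\sigma_1}$.

In particular $f_w \in S^m(\t)$. By (P4), there is a constant $g$ with $f_w = F_w/g$ for all $w \in \sigma^{-1}$. By Lemma~\ref{L:gcd} the values of the $f_w$ generate $\Z$, so $g = \pm g_\sigma(\Lambda)$. The sign does not depend on $\lambda$, since $z>0$. This proves (i) and (ii). For regular $\lambda$, the nonzero ideal $H(d,\lambda,\lambda)$ of $U/J$ has rank $\Grk J$, and this gives (iii).
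\end{proof}

\section{Combinatorics of symbols} \label{S:comb}

In this section and the next we fix $N \ge 2$, put $n = \lfloor N/2 \rfloor$, and consider the two pairs
\[
\g^\ro = \so_N, \quad \Lambda^\ro = (\tfrac N2+\Z)^n \qquad \text{and} \qquad \g^\rs = \sp_{2n}, \quad \Lambda^\rs = (\tfrac{N+1}2+\Z)^n .
\]
In both cases the integral Weyl group is the Weyl group $W_N$ of $\so_N$. For $\phi \in \{\ro,\rs\}$, we call a primitive ideal of $U(\g^\phi)$ {\em pure of type $\phi$} if its central character lies in $\Lambda^\phi$. We fix a two-sided cell of $W_N$. By (P4) it determines nilpotent orbits $\bO^\ro \sub \g^\ro$ and $\bO^\rs \sub \g^\rs$.

\subsection{Symbols and nilpotent orbits} \label{ss:symbols}

The irreducible representations of the Weyl group of type $\mathrm B_n$ are labelled by bipartitions $(\alpha;\beta)$, with $(\varnothing;1^n)$ the sign representation. Add zero parts so that $\alpha$ has one more part than $\beta$ if $N$ is odd, and the same number if $N$ is even. Write each partition in increasing order and add $0,1,2,\dots$ to its parts. This gives the two rows of a {\em symbol} $(u;v)$. We let $u$ be the row coming from $\alpha$ if $N$ is odd, and from $\beta$ if $N$ is even. For $N$ even, $(u;v)$ and $(v;u)$ have the same restriction to $W_N$, and it is irreducible unless $u=v$.

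Our two-sided cell corresponds to a {\em special} symbol, meaning that $u_1 \le v_1 \le u_2 \le \dots$. We rename this sequence $x_1 \le x_2 \le \dots \le x_M$, so $M \equiv N \bmod 2$. Let $\zeta_1 < \dots < \zeta_\ell$ be the entries that occur only once. The symbol determines the cell unless $\ell = 0$. In that case there are two cells, interchanged by the diagram automorphism.

We use the following description of the Springer correspondence, see \cite[\S13.3]{Ca} and \cite[\S10.1]{CM}.
\begin{enumerate}
\item[(S1)] The Jordan type of $\bO^\ro$ is obtained by sorting $2x_1+1,\, 2x_2,\, 2x_3+1, \dots$ into increasing order and subtracting $0,1,2,\dots$. For $\bO^\rs$ one uses $2x_1,\, 2x_2+1,\, 2x_3, \dots$ instead.
\item[(S2)] Suppose $\ell>0$. A symbol $(u;v)$ occurs in $\Spr(\bO^\ro)$ if the multiset $\{u_i+i\} \cup \{v_i+i\}$ is the same as for the special symbol. It occurs in $\Spr(\bO^\rs)$ if this holds for $\{u_i+i\} \cup \{v_i+i+1\}$.
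\end{enumerate}
For $\bO^\rs$ with $N$ even, this uses that the Weyl group of $\sp_{2n}$ generates the representation $(\alpha;\beta)$ from $\pi$, rather than $(\beta;\alpha)$. Indeed, the lowest degree in which $(\beta;\alpha)$ occurs in $S(\t)$ exceeds that for $(\alpha;\beta)$ by $|\alpha|-|\beta| \ge 0$.

\begin{Lemma} \label{L:parts}
\begin{enumerate}
\item[(i)] We have $r(\bO^\ro) - r(\bO^\rs) = \ell$. If $\ell = 0$, then both terms are zero.
\item[(ii)] The columns of $\bO^\ro$ not congruent to $N$ modulo $2$ have even multiplicity. So do the columns of $\bO^\rs$ congruent to $N$ modulo $2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write the parts given by (S1) as $p_1 \le \dots \le p_M$, and put $p_0 = 0$. For $\bO^\ro$ all parts are odd, except that an equality $x_j = x_{j+1}$ with $j$ odd gives even parts $p_j = p_{j+1}$. For $\bO^\rs$ all parts are even, except that an equality $x_j = x_{j+1}$ with $j$ even gives odd parts $p_j = p_{j+1}$. This proves (i). It also shows that $p_{j+1}-p_j$ is even for odd $j$ in the first case, and for even $j$ in the second. As $p_{j+1}-p_j$ is the number of columns of length $M-j$, we get (ii).
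\end{proof}

\subsection{Matchings} \label{ss:match}

Suppose $\ell>0$ and let $k = \lceil \ell/2 \rceil$. If $\ell$ is odd, add a formal point $\zeta_{2k}$, which we regard as lying in the row $v$. Place $\zeta_1,\dots,\zeta_{2k}$ in order around a circle. A {\em matching} is a set $D$ of $k$ noncrossing chords joining these points in pairs. The special symbol has the $\zeta_i$ with $i$ odd in the row $u$, and the others in the row $v$. So the ends of each chord lie in different rows.

Choose a set of chords of $D$ not meeting $\zeta_{2k}$, and move both ends of each of them to the other row. This gives $2^{k-1}$ distinct irreducible $W_N$-modules, and we write $[D]$ for their sum. Lusztig \cite{Lu1,Lu2} showed that each left cell $\sigma$ in our two-sided cell has $[\sigma] \cong [D_\sigma]$ for some matching $D_\sigma$. We put $\lan D,D_1 \ran = \dim\Hom_{W_N}([D],[D_1])$, and
\[
D^\ro = \{\zeta_1\zeta_2,\ \zeta_3\zeta_4,\ \dots,\ \zeta_{2k-1}\zeta_{2k}\}, \qquad D^\rs = \{\zeta_2\zeta_3,\ \zeta_4\zeta_5,\ \dots,\ \zeta_{2k}\zeta_1\}.
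\]

\begin{Lemma} \label{L:match}
\begin{enumerate}
\item[(i)] The module $[D^\phi]$ is contained in $\Spr(\bO^\phi)$.
\item[(ii)] For every matching $D$ we have $\lan D,D^\ro \ran \lan D,D^\rs \ran = 2^{k-1}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Let $\zeta_t = x_i$ and $\zeta_{t+1} = x_j$. Then $i \equiv t \bmod 2$, and the entries between $x_i$ and $x_j$ come in equal pairs. So moving $\zeta_t$ and $\zeta_{t+1}$ amounts to interchanging the entries in positions $(i,i+1), (i+2,i+3), \dots, (j-1,j)$ of the sequence $u_1,v_1,u_2,\dots$. For $t$ odd these are interchanges of $u_a$ with $v_a$, and for $t$ even of $v_a$ with $u_{a+1}$. Now apply (S2).

(ii) The common constituents of $[D]$ and $[D_1]$ correspond to the ways of assigning the points to rows so that $\zeta_{2k}$ lies in $v$ and every chord of $D \cup D_1$ meets both rows. So $\lan D,D_1 \ran = 2^{c-1}$, where $c$ is the number of cycles in $D \cup D_1$. The chords of $D$ cut the disc into $k+1$ regions. The arcs of the circle that bound a given region all correspond to chords of $D^\ro$, or all to chords of $D^\rs$. Hence $D \cup D^\ro$ and $D \cup D^\rs$ have $k+1$ cycles in total.
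\end{proof}

\section{Pure primitive ideals} \label{S:pure}

We keep the notation of Section~\ref{S:comb}. All left cells, and all pure ideals, belong to the fixed two-sided cell.

\subsection{Goldie ranks}

\begin{Lemma} \label{L:exist}
For each $\phi$ there is a multiplicity free pure ideal $J^\phi$ of type $\phi$.
\end{Lemma}

\begin{proof}
Remove pairs of equal columns from $\bO^\phi$ for as long as possible. This gives an orbit $\bO_0$ with distinct columns, from which $\bO^\phi$ is induced by steps of type I. By Lemma~\ref{L:parts}(ii), the entries of the central character of $\cJ(\bO_0)$ lie in the class modulo $\Z$ that defines $\Lambda^\phi$. So we can induce from $\cJ(\bO_0)$ to obtain a pure ideal of type $\phi$. It is multiplicity free by Lemma~\ref{L:degree} and Theorem~\ref{T:orbit}(iii). The Jordan type determines the special symbol, so this ideal belongs to our two-sided cell, after changing the sign of the last coordinate if necessary when $\ell=0$.
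\end{proof}

We write $\sigma^\phi$ for the left cell of $J^\phi$. For integral central characters, part (i) of the next theorem is due to Losev \cite{Lo3}, and the comparison with a multiplicity free ideal is his idea. The new case is that of $\sp_{2n}$ with $N$ even, but the proof covers all cases at once.

\begin{Theorem} \label{T:pure}
Let $J = I_\sigma(\lambda)$ be pure of type $\phi$.
\begin{enumerate}
\item[(i)] We have $\Grk J = \dim V_J$.
\item[(ii)] There is a simple bimodule with left annihilator $J$ and right annihilator $J^\phi$. Every such bimodule has left rank $1$ and right rank $y(J)\Grk J$.
\item[(iii)] We have $y(J) = \lan D_\sigma,D^\phi \ran$ if $\ell>0$, and $y(J) = 1$ if $\ell=0$.
\end{enumerate}
\end{Theorem}

\begin{proof}
For pure ideals $J_1,J_2$ of type $\phi$, with left cells $\sigma_1,\sigma_2$, let $b(J_1,J_2)$ be the number of simple bimodules with these left and right annihilators. A central character has $\delta$ dominant representatives in $\Lambda^\phi$, where $\delta = 2$ if $\phi = \rs$ and $N$ is even, and $\delta = 1$ otherwise. If $\delta=2$, then by (P1) the two left cells attached to an ideal differ by the diagram automorphism. So \S\ref{ss:HC} and (P2) give
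\begin{equation} \label{e:count}
b(J_1,J_2) = \delta\lan D_{\sigma_1},D_{\sigma_2} \ran \quad \text{if } \ell>0, \qquad b(J_1,J_2) = 1 \quad \text{if } \ell=0.
\end{equation}

In particular there is a bimodule $H$ as in (ii). The equivariant bimodule $H_\dagger$ is simple, and $U(\g,e)$ acts on the right by a character. As a left module, $H_\dagger$ is the sum of the $y(J)$ conjugates of $V_J$, each with the same multiplicity $t$. We claim that
\begin{equation} \label{e:ineq}
b(J^\phi,J)\, y(J)\, t^2 \le b(J^\phi,J^\phi).
\end{equation}

Let $H'$ be a simple bimodule with left annihilator $J^\phi$ and right annihilator $J$. Then
\[
\big((H' \otimes_U H)_\dagger\big)^* = \Hom_{U(\g,e)}\big(H_\dagger, (H'_\dagger)^*\big),
\]
and this space is nonzero. The algebra $U(\g,e)$ acts on both sides of $(H' \otimes_U H)_\dagger$ by the same character, so $Q^\circ$ acts trivially. Moreover the adjoint actions on $H$ and $H'$ factor through $\SO_N$ or $\Sp_{2n}$. So $Q$ acts on this space through a finite abelian group, and the space is a sum of characters $\psi$ of $Q$.

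An eigenvector for $\psi$ is an isomorphism of simple equivariant bimodules $H_\dagger \otimes \psi \to (H'_\dagger)^*$. Hence the space has dimension $y(J)t^2$, each $\psi$ occurs at most once, and $\psi$ determines $H'$. By \S\ref{ss:HC}, each one dimensional summand of $(H' \otimes_U H)_\dagger$ comes from a simple bimodule with both annihilators equal to $J^\phi$. This proves \eqref{e:ineq}.

If $\ell=0$, then \eqref{e:count} and \eqref{e:ineq} give $y(J) = t = 1$. Suppose $\ell>0$, and let $\bar\phi$ be the type other than $\phi$. By \eqref{e:BL} and Lemma~\ref{L:match}(i), we have $\lan D_\sigma,D^\phi \ran \le y(J)$. For $J = J^\phi$ this gives $\lan D_{\sigma^\phi},D^\phi \ran = 1$, so $[D_{\sigma^\phi}] = [D^{\bar\phi}]$ by Lemma~\ref{L:match}(ii). Using that lemma again,
\[
y(J)t^2 \le \frac{b(J^\phi,J^\phi)}{b(J^\phi,J)} = \frac{2^{k-1}}{\lan D_\sigma,D^{\bar\phi} \ran} = \lan D_\sigma,D^\phi \ran \le y(J).
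\]
So in all cases (iii) holds and $t=1$. Thus $\mult H = y(J)\dim V_J$. By \eqref{e:rank}, the right rank of $H$ is $y(J)\dim V_J$ and its left rank is $\Grk J/\dim V_J$. The latter is a positive integer and is at most $1$. This proves (i) and (ii).
\end{proof}

\subsection{Comparison of the two types}

We use a superscript $\phi$ for the polynomials $p_\sigma$, $q_w$ and the integers $z_w$ attached to $\g^\phi$. We write $y^\phi(\sigma)$ for the number in \eqref{e:BL}. By Theorem~\ref{T:pure}(iii) and Lemmas~\ref{L:parts}(i) and \ref{L:match}(ii),
\begin{equation} \label{e:yy}
y^\ro(\sigma)\,y^\rs(\sigma) = 2^{h(\bO^\ro)-h(\bO^\rs)}.
\end{equation}
Define
\[
\kappa(\sigma) = g_\sigma(\Lambda^\rs)/g_\sigma(\Lambda^\ro).
\]
For a pure ideal $J = I_\sigma(\lambda)$ we put $\kappa(J) = \kappa(\sigma)$. This is unambiguous, because the diagram automorphism preserves $\Lambda^\ro$ and $\Lambda^\rs$. In rank zero we put $\kappa = 1$.

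The relevant coset of $X$ is $\Lambda^\rs$ for $\Sp_{2n}$, and $\Lambda^\ro \cup \Lambda^\rs$ for $\Spin_N$. By Theorem~\ref{T:pure}(ii), with the sides interchanged, some $q^\ro_w$ with $w \in \sigma^{-1}$ takes the value $1$ on $\Lambda^\ro$. So $g_\sigma(\Lambda^\ro \cup \Lambda^\rs) = g_\sigma(\Lambda^\ro)$, and Proposition~\ref{P:rank} gives
\begin{equation} \label{e:pq}
q^\phi_w = F_w/g_\sigma(\Lambda^\phi), \qquad p^\phi_\sigma = F_d/g_\sigma(\Lambda^\phi).
\end{equation}
In particular, $\kappa(\sigma)$ is the greatest common divisor of the integers $q_w^\ro(\mu)$ for $w \in \sigma^{-1}$ and $\mu \in \Lambda^\rs$. As the $\Z$-span of these $q_w^\ro$ is $W_N$-stable, it is enough to take $\mu$ dominant.

\begin{Lemma} \label{L:spin}
The ideal $J^\ro$ can be chosen so that $\kappa(\sigma^\ro) = 2^{h(\bO^\ro)}$.
\end{Lemma}

\begin{proof}
Put $r = r(\bO^\ro)$ and $h = h(\bO^\ro)$. We first show that $2^h$ divides $\kappa(\sigma^\ro)$. Let $H$ be a simple bimodule with right annihilator $J^\ro$ and left central character in $\Lambda^\rs$. Its right rank is $\dim H_\dagger$, and the kernel of $\Spin_N \to \SO_N$ acts nontrivially on $H_\dagger$. Choose the $r$ irreducible $\sl_2$-summands of $\C^N$ of odd dimension to be mutually orthogonal. Let $\gamma_i$ be the product in the Clifford algebra of an orthonormal basis of the $i$th summand. The $\gamma_i$ anticommute, and the products $\gamma_i\gamma_j$ lie in $Q$. So $H_\dagger$ is a module for the even part of a Clifford algebra on $r$ generators, and its dimension is divisible by $2^h$.

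It remains to show that $\kappa(\sigma^\ro)$ divides $2^h$. Let $\bc$ be the columns of the orbit $\bO_0$ in the proof of Lemma~\ref{L:exist}, so that $\cJ(\bO_0) = I_\bc$ and $r(\bc) = r$. We induce the irreducible $\l$-module of highest weight $\nu-\rho$, where $\nu = (\nu_1,\nu_0)$ and $\nu_0$ is $\lambda_\bc$ in decreasing order. Choose $\nu_1$ so that $\nu$ is negative on the coroots of all roots in the nilradical of $\p$. For any weight with this property the induced module is irreducible, and it has the same Bernstein multiplicity as the inducing module.

Write $\nu = w\lambda$ with $\lambda$ dominant and $w$ compatible with $\lambda$. By (P3) we get $p^\ro_{\sigma^\ro} \circ w^{-1} = f_1f_0$. Here $f_1$ is the Weyl dimension polynomial of $\bigoplus_i \gl_{k_i}$, and $f_0$ lies in the special representation $\pi_0$ attached to $I_\bc$. The polynomial $f_1$ takes the value $1$ at $\nu_1$ and at $\nu_1+(\frac12,\dots,\frac12)$. After permuting coordinates, we therefore have $f_0(\lambda_\bc) = 1$, and $\kappa(\sigma^\ro)$ divides the value of $f_0$ at every weight with entries in $\frac{N+1}2+\Z$. We will show that $2^h$ is a sum of such values. This is clear if $\bc$ is empty, so we assume that it is not.

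For each string of $\bc$, form $\prod_{i<j}(t_i^2-t_j^2)$ in the coordinates $t_i$ of that string. Multiply it by $\prod_i t_i$ if $N$ is odd and the sign is $-$, or if $N$ is even and the sign is $+$. Let $P$ be the product of these polynomials. Then $P$ is Macdonald's generator of the representation $(\alpha;\beta)$ in its lowest degree, see \cite[\S11.4]{Ca}. Here the columns of $\beta$ are the lengths of the strings with the extra factor, and the columns of $\alpha$ are the lengths of the others. In terms of the Jordan type $(p_1 \ge p_2 \ge \dots)$ of $\bO_0$, this means that
\[
(\alpha_i,\beta_i) = \begin{cases} (\lfloor p_{2i-1}/2 \rfloor, \lceil p_{2i}/2 \rceil) & \text{if $N$ is odd,} \\ (\lceil p_{2i-1}/2 \rceil, \lfloor p_{2i}/2 \rfloor) & \text{if $N$ is even.} \end{cases}
\]
This bipartition is special, and (S1) sends it to $(p_1,p_2,\dots)$. Hence $P \in \pi_0$.

Since $I_\bc$ is maximal, no other primitive ideal has the same central character and associated variety. So by (P3) and (P4), every $\Stab(\lambda_\bc)$-invariant linear form on $\pi_0$ is a multiple of evaluation at $\lambda_\bc$. Let $\mu$ be obtained from $\lambda_\bc$ by adding $\frac12$ to the entries in strings of sign $-$, and subtracting $\frac12$ from the other entries. Let $\Omega$ be the $\Stab(\lambda_\bc)$-orbit of $\mu$. Then
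\begin{equation} \label{e:sum}
\sum_{\omega \in \Omega} f_0(\omega) = \sum_{\omega \in \Omega} P(\omega)/P(\lambda_\bc).
\end{equation}

Each $\omega \in \Omega$ is obtained by raising or lowering every entry of $\lambda_\bc$ by $\frac12$. Suppose that a positive entry in a string of sign $-$ is lowered, and consider the smallest such entry in that string. Either it becomes zero and $N$ is odd, or it acquires the same square as the next entry. In both cases $P(\omega)=0$. Now the number of raised entries of each positive value is the same for $\omega$ as for $\mu$. So if $P(\omega) \ne 0$, then $\omega$ agrees with $\mu$ wherever $\lambda_\bc$ is nonzero.

For $N$ odd this leaves only $\omega = \mu$. For $N$ even it leaves $2^{a-1}$ weights, where $a$ is the number of parts of sign $-$, and $P$ takes the value $P(\mu)$ at each. Weyl's formula for the dimensions of the spin and half spin modules gives
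\[
P(\mu)/P(\lambda_\bc) = \prod_{c \text{ of sign } -} 2^{\lfloor (c-1)/2 \rfloor} \prod_{c \text{ of sign } +} 2^{-\lfloor c/2 \rfloor}.
\]
This is $2^{(r-1)/2}$ for $N$ odd and $2^{r/2-a}$ for $N$ even. In both cases \eqref{e:sum} equals $2^h$.
\end{proof}

\begin{Theorem} \label{T:kappa}
For every left cell $\sigma$ we have
\[
\kappa(\sigma) = 2^{h(\bO^\ro)}/y^\ro(\sigma) = 2^{h(\bO^\rs)}\,y^\rs(\sigma).
\]
In particular, $\kappa(\sigma)$ is a power of $2$.
\end{Theorem}

\begin{proof}
Choose $J^\ro$ as in Lemma~\ref{L:spin}. For any left cell $\sigma_1$, the set $\sigma \cap \sigma_1^{-1}$ is nonempty by (P2) and (P4). For $w$ in this set, \eqref{e:pq} and Proposition~\ref{P:rank}(ii) give
\[
z_w^\ro\,\kappa(\sigma) = z_w^\rs\,\kappa(\sigma_1).
\]
If $\sigma_1 = \sigma^\phi$, then $z_w^\phi = y^\phi(\sigma)$ by Theorem~\ref{T:pure}(ii). As the other scale factor is at least $1$, we obtain
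\begin{equation} \label{e:sandwich}
\kappa(\sigma^\ro)/y^\ro(\sigma) \le \kappa(\sigma) \le y^\rs(\sigma)\,\kappa(\sigma^\rs).
\end{equation}
If $\sigma = \sigma^\rs$ and $\sigma_1 = \sigma^\ro$, then also $z_w^\rs = 1$, by Theorem~\ref{T:pure}(ii) with the sides interchanged. Hence $\kappa(\sigma^\rs) = \kappa(\sigma^\ro)/y^\ro(\sigma^\rs)$. Since $y^\rs(\sigma^\rs)=1$, Lemma~\ref{L:spin} and \eqref{e:yy} show that this is $2^{h(\bO^\rs)}$. By \eqref{e:yy} again, the two ends of \eqref{e:sandwich} are equal.
\end{proof}

In the next statement the two-sided cell is arbitrary. If $\bc$ is the list of columns of a nilpotent orbit $\bO_0$, we write $h(\bc) = h(\bO_0)$.

\begin{Corollary} \label{C:pure}
A pure ideal $J$ is completely prime if and only if $J = \cJ(\bO_1)$ for an adjoint orbit $\bO_1$. In this case $J$ is induced from a multiplicity free pure ideal $I_\bc$ of the same type, where all parts of $\bc$ have the same parity and
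\[
\kappa(J) = 2^{h(\bO_1)} = 2^{h(\bc)}.
\]
\end{Corollary}

\begin{proof}
The first assertion follows from Theorems~\ref{T:pure}(i) and \ref{T:orbit}(i). Take $\bO_0$ as in Theorem~\ref{T:orbit}(iv), with columns $\bc$. A column of sign $+$ has a nonempty string and has the same parity as the next column. In the orthogonal case the first column has the parity of $N$. Since $J$ is pure, all the columns therefore have the same parity, and so $\cJ(\bO_0) = I_\bc$. Finally $y(J) = \mult(U/J)$ is the degree in Lemma~\ref{L:degree}, and we substitute this into Theorem~\ref{T:kappa}.
\end{proof}

\section{Completely prime primitive ideals} \label{S:class}

We return to $\g = \sp_N$ or $\so_N$, with arbitrary central character. Let $\tau$ be the diagram automorphism that changes the sign of the last coordinate if $\g = \so_{2n}$, and the identity otherwise.

\subsection{The factors of a primitive ideal} \label{ss:factors}

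Call $\nu \in \C^n$ {\em reduced} if $\nu_i+\nu_j \in \Z$ implies $2\nu_i \in \Z$. Any weight can be made reduced by changing signs of entries. So by (P1), every primitive ideal is $I(\nu)$ or $\tau I(\nu)$ for some reduced $\nu$.

Let $\nu$ be reduced. We split it into subsequences and regard each as a weight:
\begin{itemize}
\item $\nu'$ consists of the entries in $\frac N2+\Z$, and is a weight for a Lie algebra $\g'$ of the same type (B, C or D) as $\g$;
\item $\nu''$ consists of the entries in $\frac{N+1}2+\Z$, and is a weight for a symplectic Lie algebra $\g''$;
\item for each other class $\theta \in \C/\Z$, the entries in $\theta$ form a weight $\nu^\theta$ for a general linear Lie algebra $\g^\theta$.
\end{itemize}
The {\em factors} of $J = I(\nu)$ are $J' = I(\nu')$, $J'' = I(\nu'')$ and the $J^\theta = I(\nu^\theta)$. The ideals $J'$ and $J''$ are pure. The integral Weyl group $W_\Lambda$ of $\nu$, as a Coxeter group acting on $\C^n$, is the product of those of $\nu'$, $\nu''$ and the $\nu^\theta$. The factors of $I_\bc$ are $I_{\bc'}$ and $I_{\bc''}$, and they are multiplicity free by Theorem~\ref{T:orbit}(ii).

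A {\em segment} is a sequence $(a,a-1,\dots,a-k+1)$. Suppose that $\mu$ is a list of segments followed by the entries of $\lambda_\bc$ in decreasing order. This determines a standard parabolic subalgebra. We write $\Delta(\mu)$ for the module induced from the irreducible $\l$-module of highest weight $\mu-\rho$. For admissible $\bc$ the ideal $I_\bc$ is stable under $\tau$, and the ideals induced from it are the ideals $\Ann\Delta(\mu)$ and their images under $\tau$. If $\mu$ is reduced, then $\mu'$, $\mu''$ and the $\mu^\theta$ inherit the same form.

\begin{Lemma} \label{L:factors}
Let $\nu$ and $\mu$ be reduced weights.
\begin{enumerate}
\item[(i)] If $\mu \in W_\Lambda\nu$, then $I(\nu) \sub I(\mu)$ if and only if the same inclusion holds for each factor.
\item[(ii)] Suppose that $I(\nu)$ and $I(\mu)$ have the same factors, except that possibly $I(\nu') = \tau I(\mu')$. Then $I(\nu)$ equals $I(\mu)$ or $\tau I(\mu)$.
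\item[(iii)] Suppose that $\Delta(\mu)$ is defined and has primitive annihilator. Then this annihilator has factors $\Ann\Delta(\mu')$, $\Ann\Delta(\mu'')$ and $\Ann\Delta(\mu^\theta)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (i) follows from (P1), as the poset of left cells of a product is the product of the posets.

For (ii), note that by (P1) we may interchange adjacent entries of $\nu$ that are not congruent modulo $\Z$. This changes neither $I(\nu)$ nor its factors. If $\nu'$ or $\nu''$ has integral Weyl group of type D, we may also move its last entry to position $n$ and change its sign. For $\sp_N$ this is a reflection in a simple root that is not integral, and for $\so_N$ it is $\tau$. So $I(\nu)$ changes at most by $\tau$. The operation replaces $I(\nu')$ by $\tau I(\nu')$ in the first case, and it preserves $I(\nu'')$ in the second. Using these moves we can assume that the factors are equal and that $\mu \in W_\Lambda\nu$. Now apply (i).

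For (iii), apply (P2) to $\l$ and to $\g$. This shows that for $w$ in the integral Weyl group of $\mu$, the multiplicity $[\Delta(\mu):L(w\mu)]$ is the product of the corresponding multiplicities for $\Delta(\mu')$, $\Delta(\mu'')$ and the $\Delta(\mu^\theta)$. These modules have primitive annihilators by Conze's theorem. If a module of finite length has a prime annihilator, then this is the smallest of the annihilators of its composition factors. So the result follows from (i).
\end{proof}

\begin{Theorem} \label{T:product}
Let $J = I(\nu)$ with $\nu$ reduced. Then
\[
\Grk J = \gamma \cdot \Grk J' \cdot \Grk J'' \cdot \prod_\theta \Grk J^\theta,
\]
where $\gamma = 1$ if $\g = \sp_N$, and $\gamma = \max\{1, \kappa(J'')/\kappa(J')\}$ if $\g = \so_N$.
\end{Theorem}

\begin{proof}
Write $J = I_\sigma(\lambda)$ with $\lambda \in W_\Lambda\nu$ dominant. The left cell $\sigma$, its distinguished involution $d$ and the based module $[\sigma]$ are the products of those for the factors. So we can take each $F_w$ to be the product of the corresponding polynomials for the factors. The set $\Lambda_1 = \nu+\Z^n$ is also a product, so $g_\sigma(\Lambda_1)$ is the product of the corresponding numbers. By Proposition~\ref{P:rank}(iii) and \eqref{e:pq},
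\[
\Grk J = \frac{F_d(\lambda)}{g_\sigma(\nu+X)}, \qquad \Grk J' \cdot \Grk J'' \cdot \prod_\theta \Grk J^\theta = \frac{F_d(\lambda)}{g_\sigma(\Lambda_1)}.
\]
For $\sp_N$ we have $\nu+X = \Lambda_1$, and we are done.

For $\so_N$ we have $\nu+X = \Lambda_1 \cup \Lambda_2$, where $\Lambda_2 = \Lambda_1+(\frac12,\dots,\frac12)$. This shift changes $\Lambda^\ro$ to $\Lambda^\rs$ for $\g'$, and $\Lambda^\rs$ to $\Lambda^\ro$ for $\g''$. It does not affect the values of the coroots of $\g^\theta$. Therefore
\[
g_\sigma(\Lambda_2) = g_\sigma(\Lambda_1)\,\kappa(J')/\kappa(J'').
\]
By Theorem~\ref{T:kappa} the ratio $\kappa(J')/\kappa(J'')$ lies in $2^\Z$. Hence $g_\sigma(\nu+X)$ is the smaller of $g_\sigma(\Lambda_1)$ and $g_\sigma(\Lambda_2)$.
\end{proof}

\subsection{Proof of the classification}

Both sets of ideals in Theorem~\ref{T:intro} are stable under $\tau$. So that theorem is contained in the following one.

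\begin{Theorem} \label{T:main}
Let $\g = \sp_N$ or $\so_N$. Every ideal induced from some $I_\bc$ with $\bc$ admissible is primitive and completely prime. Moreover, for $J = I(\nu)$ with $\nu$ reduced, the following are equivalent.
\begin{enumerate}
\item[(a)] The ideal $J$ is completely prime.
\item[(b)] All factors of $J$ are completely prime, and if $\g = \so_N$ then $\kappa(J'') \le \kappa(J')$.
\item[(c)] The ideal $J$ is induced from $I_\bc$ for an admissible $\bc$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Conditions (a) and (b) are equivalent by Theorem~\ref{T:product}.

Let $\bc$ be a partition into distinct parts. The factors of $I_\bc$ are multiplicity free, so Theorem~\ref{T:kappa} gives $\kappa(I_{\bc'}) = 2^{h(\bc')}$ and $\kappa(I_{\bc''}) = 2^{h(\bc'')}$. In the orthogonal case, the inequality $h(\bc'') \le h(\bc')$ reads
\[
r(\bc'')/2 \le \max\{0, \lfloor (r(\bc')-1)/2 \rfloor\}.
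\]
The integer $r(\bc'')$ is even, and it is zero only if $\bc''$ is empty. So this inequality says that $\bc$ is admissible. Thus $I_\bc$ is completely prime if and only if $\bc$ is admissible. Conze's theorem now gives the first assertion, and shows that (c) implies (a).

Assume (b). Apply Corollary~\ref{C:pure} to $J'$ and $J''$, and M\oe glin's theorem \cite{Mo} to each $J^\theta$. This gives weights $\mu'$, $\mu''$ and $\mu^\theta$ with
\[
J' = \Ann\Delta(\mu') \text{ up to } \tau, \qquad J'' = \Ann\Delta(\mu''), \qquad J^\theta = \Ann\Delta(\mu^\theta).
\]
Here $\mu^\theta$ is a list of segments. The weights $\mu'$ and $\mu''$ are lists of segments followed by the entries of $\lambda_{\bc'}$ and $\lambda_{\bc''}$, for partitions $\bc'$ and $\bc''$ with $\kappa(J') = 2^{h(\bc')}$ and $\kappa(J'') = 2^{h(\bc'')}$. The parts of $\bc'$ have the parity of $N$, and those of $\bc''$ have the other parity. So their union $\bc$ has distinct parts, and it is admissible by (b).

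Let $\mu$ consist of all the segments, keeping their order within each class, followed by the entries of $\lambda_\bc$ in decreasing order. Then $\Ann\Delta(\mu)$ is primitive by the first assertion. By parts (iii) and (ii) of Lemma~\ref{L:factors}, it equals $J$ or $\tau J$. Hence (c) holds.
\end{proof}

In type A the map $\cJ$ is a bijection from adjoint orbits to completely prime primitive ideals, by \cite{Mo} and \cite[Theorem 5.3]{Lo4}. So Theorem~\ref{T:main}, Lemma~\ref{L:factors}(i), Corollary~\ref{C:pure} and Theorem~\ref{T:orbit}(i) give the following parametrization.

\begin{Corollary} \label{C:param}
Let $\lambda$ be a reduced weight. The completely prime primitive ideals of $U(\g)$ with central character $\lambda$ are in bijection with the tuples of adjoint orbits $\bO' \sub \g'$, $\bO'' \sub \g''$, $\bO^\theta \sub \g^\theta$ such that:
\begin{enumerate}
\item[(i)] the ideals $\cJ(\bO')$, $\cJ(\bO'')$, $\cJ(\bO^\theta)$ have central characters $\lambda'$, $\lambda''$, $\lambda^\theta$; and
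\item[(ii)] if $\g = \so_N$, then $r(\bO'') = 0$ or $r(\bO'') < r(\bO')$.
\end{enumerate}
A tuple corresponds to the ideal whose factors are listed in (i).
\end{Corollary}

We finish by determining the rigid ideals.

\begin{proof}[Proof of Corollary~\ref{C:rigid}]
By Theorem~\ref{T:intro}, a rigid ideal is $I_\bc$ for an admissible partition $\bc$ of $N$. These ideals are pairwise distinct, because $\bc$ can be read off from the associated varieties of the factors.

Suppose that $I_\bc$ is not rigid. By Theorem~\ref{T:intro}, M\oe glin's theorem and induction in stages, it is induced from $I_\bd$ for an admissible $\bd$ with $|\bd|<N$. By Lemma~\ref{L:factors}, the orbits with columns $\bc'$ and $\bc''$ are induced from those with columns $\bd'$ and $\bd''$, with at least one step in total. As $\bc$ has distinct parts, the last step in either factor has type II. The resulting Jordan type has a part $j$ of multiplicity $2$, where $j$ is odd in the orthogonal case and even in the symplectic case. So its $j$th column is a removable part of $\bc$, and (i) fails.

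If $\g = \so_N$, then \S\ref{ss:ind} also gives $r(\bd'') \ge r(\bc'')$ and
\[
r(\bc') - r(\bc'') \ge r(\bd') - r(\bd'') + 2.
\]
If $\bc''$ is not empty, then neither is $\bd''$, and the right hand side is at least $3$ because $\bd$ is admissible. So (ii) fails too.

Conversely, suppose that (i) and (ii) both fail. Let $c$ be a removable part, and let $\bd$ be obtained by deleting $c$ and $c-2$ from $\bc$. For $\so_N$ this lowers $r(\bc')-r(\bc'')$ by $2$, so $\bd$ is admissible in all cases. Induce from $I_\bd$ using the segment $(\frac c2-1,\dots,1-\frac c2)$. The result is a primitive ideal with central character $\lambda_\bc$. In the factor that contains this segment, the induction is a step of type II, and it restores the columns $c$ and $c-2$. So by Lemma~\ref{L:factors}(iii), each factor has the same associated variety as the maximal ideal containing it, and hence is maximal. By Lemma~\ref{L:factors}(i) the induced ideal is $I_\bc$, which is therefore not rigid.
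\end{proof}

\end{document}
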